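\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\mH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\tM}{\widetilde M}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\lc}{\llcorner}
\DeclareMathOperator{\reg}{reg}
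\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Infinitely many free boundary minimal hypersurfaces]{Infinitely many free boundary minimal hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li and Zhou proved that every compact Riemannian manifold with boundary, of dimension between three and seven, contains a free boundary minimal hypersurface. We prove that every compact Riemannian manifold of dimension at least three contains infinitely many, each smoothly embedded outside a set of codimension seven. The metric is arbitrary, and the boundary may be non-convex or empty. In particular, Song's solution of Yau's conjecture extends to closed manifolds of every dimension.
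\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem and main results}

The min-max theory of Almgren \cite{Alm}, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} produces a minimal hypersurface in every closed Riemannian manifold $M^{n+1}$, $n\ge2$. This hypersurface is smooth outside a set of dimension at most $n-7$. When $M$ has boundary, the corresponding objects are \emph{free boundary} minimal hypersurfaces, which lie in $M$ and meet $\partial M$ orthogonally along their own boundary. De Lellis and Ramic \cite{DR} constructed one when $\partial M$ is convex. Li and Zhou \cite[Theorem 1.1]{LZ} did so for $2\le n\le6$ with no assumption on $\partial M$. In that generality the interior of the hypersurface may touch $\partial M$.

Yau \cite{Yau} conjectured that a closed three-manifold contains infinitely many minimal surfaces. In the setting above, his problem reads as follows.

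\begin{question}\label{Q}
Does every compact Riemannian manifold $M^{n+1}$, $n\ge 2$, with or without boundary, contain infinitely many free boundary minimal hypersurfaces whose singular sets have dimension at most $n-7$?
\end{question}

For $2\le n\le6$ the answer is yes. The closed case was settled by Song \cite{Song}, after work of Marques--Neves \cite{MN} and Irie--Marques--Neves \cite{IMN}. The case with boundary was settled by Z.~Wang \cite{Wang}, after the generic result of Guang--Li--Wang--Zhou \cite{GLWZ}. For $n\ge7$, the best general results that we know of are these:
\begin{itemize}
\item[(1)] If $M$ is closed and the metric is \emph{generic}, there are infinitely many (Y.~Li \cite{YLi}).
\item[(2)] If $M$ has boundary, there is at least \emph{one} (Bellettini--Li--Parise--Sarnataro \cite[Theorem 1.8]{BLPS}).
\end{itemize}
We answer Question \ref{Q} in every dimension and for every metric.

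\begin{theorem}\label{T:main}
Let $n\ge2$, and let $M^{n+1}$ be a smooth compact Riemannian manifold with possibly empty boundary. There are infinitely many distinct compact sets $\Ga\subset M$, each the closure of a smooth, connected, embedded hypersurface $\reg\Ga$ of finite area, such that
\begin{itemize}
\item[(i)] $\reg\Ga$ is minimal, and is stable in a neighborhood of each point of $\Ga$;
\item[(ii)] the (possibly empty) boundary of $\reg\Ga$ lies on $\partial M$, and $\reg\Ga$ is orthogonal to $\partial M$ along it;
\item[(iii)] $\Ga\setminus\reg\Ga$ has Hausdorff dimension at most $n-7$. It is empty if $n\le6$ and finite if $n=7$.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(a)] As in \cite{LZ,Wang,BLPS}, the interior of $\reg\Ga$ may touch $\partial M$. We do not address the properness conjectures of \cite{LZ}.
\item[(b)] The main analytic input is the compactness theorem for stable hypersurfaces, Theorem \ref{T:cpt} below. It is due to Schoen--Simon in the interior and to the recent preprint \cite{BLPS} at the boundary. The min-max theory that we need is developed here.
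\end{itemize}
\end{remark}

\begin{corollary}
Every closed Riemannian manifold of dimension $n+1\ge8$ contains infinitely many closed minimal hypersurfaces that are smoothly embedded outside a set of dimension at most $n-7$.
\end{corollary}

Since $\R^{n+1}$ contains no non-zero compactly supported stationary varifold, we also obtain the following.

\begin{corollary}
Every smooth compact domain in $\R^{n+1}$, $n\ge2$, contains infinitely many hypersurfaces as in Theorem \ref{T:main} with non-empty free boundary.
\end{corollary}

\subsection{Main ideas of the proof}

The overall plan is Song's \cite{Song}. Suppose that there are only finitely many minimal hypersurfaces. Cutting along some of them leaves a \emph{core} $U$ in which any two minimal hypersurfaces meet. One attaches cylinders to $U$, realizes the widths of the resulting space inside $U$, and reaches a contradiction by a counting argument that goes back to \cite{MN}.

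Song realizes the widths by using foliations near $\partial U$ and smooth approximations of the cylindrical extension. Neither is available when $\partial U$ is singular. We replace them by three ingredients.

First, we run the min-max directly on the singular space, but over a smaller class of sets: in each cylinder the boundary must consist of whole slices. The widths $c_p$ are defined by the cohomological index of the sublevel sets of perimeter, which are compact in $L^1$. No regularity theory is then needed in the cylinders. Inside $U$ we prove regularity by a penalization, in the spirit of the selection principle of Cicalese--Leonardi \cite{CL}. This avoids the gluing of successive replacements.

Second, we make no attempt to show that every critical object stays away from $\partial U$. We deform whole sweepouts instead. Intersecting with chains of outward minimizing sets (compare \cite{HI}) empties a collar of $\partial U$. After that, the slices can be pushed out of the cylinders at no cost. This also gives the strict inequality $c_p>c_{p-1}+a$, where $a$ is the largest area of a slice. Because it is strict, the counting needs no Weyl law, no area comparison and no parity of multiplicities.

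Third, this deformation requires the minimal hypersurfaces in $U$ to lie at positive distance from $\partial U$. We therefore prove a strong maximum principle that holds at singular points on $\partial M$ (Theorem \ref{T:max}).

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S:pre} collects facts about singular hypersurfaces and their sides. Section \ref{S:am} introduces cylindrical extensions and proves the regularity of almost minimizing measures. Section \ref{S:mm} contains the min-max construction, and Section \ref{S:proof} the proof of Theorem \ref{T:main}. The maximum principle is proved in Appendix \ref{A:max}.

\section{Definitions and preliminary results}\label{S:pre}

In this section we state the compactness theorem and the maximum principle, and then prove three elementary lemmas.

We may assume that $M$ is connected and is a domain in a closed manifold $\tM$. Open subsets of $M$ are relatively open, and a ball is the intersection of $M$ with a geodesic ball of $\tM$. We write $N_\rho(\cdot)$ for the $\rho$-neighborhood in the intrinsic distance of $M$. The volume of $E$ is $|E|$, and $\Per(E;O)$ is its perimeter in $O\setminus\partial M$. Sets of finite perimeter are taken modulo null sets. We fix a smooth function $t\geq 0$ on $M$ that equals $\dist(\cdot,\partial M)$ near $\partial M$.

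\subsection{Singular free boundary minimal hypersurfaces}

\begin{definition}
Let $\Ga$ be a relatively closed subset of an open set $O\subset M$. A point belongs to $\reg\Ga$ if, near it, $\Ga$ is a smooth embedded hypersurface with zero mean curvature whose boundary $\partial\Ga$, if any, lies on $\partial M$, with $\Ga\perp\partial M$ along $\partial\Ga$. Points of $(\reg\Ga\setminus\partial\Ga)\cap\partial M$ are \emph{touching points}. We put $\sing\Ga=\Ga\setminus\reg\Ga$.

We call $\Ga$ a \emph{minimal hypersurface in $O$} if $\reg\Ga$ is dense in $\Ga$, the area is locally finite, and $\dim\sing\Ga\le n-7$ (so that $\sing\Ga=\emptyset$ if $n\le 6$). It is \emph{stable} if
\[
Q(f):=\int_\Ga|\nabla f|^2-\big(|A|^2+\Ric(\nu,\nu)\big)f^2-\int_{\partial\Ga}\mathrm{II}_{\partial M}(\nu,\nu)f^2\ \ge0
\]
for all Lipschitz $f$ with compact support in $\reg\Ga$.

We denote by $\cM$ the set of non-empty minimal hypersurfaces in $M$ that have connected regular part and are stable in a neighborhood of each of their points.
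\end{definition}

Our aim is to show that $\cM$ is infinite.

\begin{theorem}[Compactness; {\cite{SS}, \cite[Theorem 1.1, Remarks 1.2 and 1.3]{BLPS}}]\label{T:cpt}
Let $g_k\to g$ smoothly on $O$. Let $Z_k\subset\Ga_k$ be relatively closed in $O$, with $\mH^{n-2}\lc Z_k$ locally finite. Suppose that $\Ga_k\setminus Z_k$ is dense in $\Ga_k$, consists of regular points for $g_k$, and is stable. Suppose also that the areas are locally uniformly bounded.

Then each $\Ga_k$ is a stationary varifold with free boundary. A subsequence converges as varifolds to a stable minimal hypersurface $\Ga$ in $O$, with integer multiplicity that is locally constant on $\reg\Ga$. The convergence is smooth and graphical away from $\sing\Ga$. If $n=7$, then $\sing\Ga$ is discrete.
\end{theorem}

In \cite{BLPS} this is formulated for two-sided hypersurfaces in a fixed complete manifold. Two-sidedness is automatic in small balls. The sheeting theorems on which the result rests \cite[Theorems 1.12 and 1.15]{BLPS} are local, with constants depending only on $n$ and on bounds for the ambient geometry. We therefore use it, as is customary, locally and for converging metrics. This includes blow-up sequences. We record three consequences.

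\smallskip
(R1) Take a constant sequence. Then a single $\Ga_k$ as in Theorem \ref{T:cpt} is a stable minimal hypersurface.

(R2) Let $\mathbf C$ be a tangent cone at $y$ of a stable minimal hypersurface. If $\mathbf C$ lies in a hyperplane, then $\mathbf C$ has no singular points, so $y$ is regular. Moreover, testing stationarity with $(1-|w|^2)_+v$ gives
\begin{equation}\label{E:balance}
\int_{B_1}w\cdot v\ d\|\mathbf C\|(w)=0
\end{equation}
for every vector $v\in T_y\tM$, provided that $v$ is tangent to $\partial M$ when $y\in\partial M$.

(R3) Let $\Ga\in\cM$. By monotonicity \cite{GJ}, the area of $\Ga$ is bounded below in terms of $M$, and its area in balls of radius $r$ is at most $Cr^n$. So if $Z$ is compact and $\mH^{n-2}(Z)=0$, there are cutoffs $0\le\chi\le1$ vanishing near $Z$ with $\chi\to1$ a.e.\ and $\int_\Ga|\nabla\chi|^2\to0$. The divergence theorem for $|v|\nabla t$ gives $\int_{\partial\Ga}|v|\le C\int_\Ga(|\nabla v|+|v|)$. Local stability then implies $\int_\Ga|A|^2<\infty$, and the Michael--Simon inequality \cite{MS} implies
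\begin{equation}\label{E:MS}
\|v\|_{L^{n/(n-1)}(\Ga)}\le C\int_\Ga(|\nabla v|+|v|)\qquad\text{for Lipschitz }v.
\end{equation}

\begin{theorem}[Strong maximum principle]\label{T:max}
If $\Ga,\Ga'\in\cM$ and $\mH^{n-1}(\Ga\cap\Ga')=0$, then $\Ga\cap\Ga'=\emptyset$.
\end{theorem}

Away from $\partial M$ this follows from work of Simon \cite{Simon}, Ilmanen \cite{Ilm} and Wickramasekera \cite{Wic}. The proof in Appendix \ref{A:max} uses only (R1)--(R3) and Theorem \ref{T:cpt}.

\subsection{Sides and collars}

A \emph{side} of $\Ga\in\cM$ is a component of the unit normal bundle of $\reg\Ga$. There are one or two sides. Given a point $(q,\nu)$ of a side, let $s$ be the signed distance to a smooth local extension of $\Ga$, with $\nabla s(q)=\nu$. The sets $B^+=B\cap\{s>0\}$, for small balls $B\subset M$ about $q$, are the \emph{one-sided neighborhoods} of $(q,\nu)$.

We call $(q,\nu)$ a \emph{cusp} if $q$ is a touching point and $\nu$ points out of $M$. At a cusp, $B^+$ has volume density zero at $q$. At every other point $B^+$ is connected. A side is \emph{full} if it contains no cusp. An open set is \emph{adjacent} to a side if it meets every one-sided neighborhood of some point of that side.

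Every component of $N_\rho(\Ga)\setminus\Ga$ is adjacent to a side, because $N_\rho(\Ga)\setminus\sing\Ga$ is connected. Exactly one component is adjacent to a given full side $\Si$. We call it the \emph{collar} $\Om^\rho$ of $\Si$.

\begin{lemma}\label{L:collar}
For small $\rho$, the collar $\Om^\rho$ of a full side is not adjacent to any other side of $\Ga$. Consequently $\Om^{\rho'}=\Om^\rho\cap N_{\rho'}(\Ga)$ for $\rho'<\rho$.
\end{lemma}

\begin{proof}
We may assume that $\Ga$ has two sides. In each small interior ball, $\Ga$ is a cycle mod $2$. It therefore bounds a set, which is unique up to complement. These local choices form a double cover of $M\setminus\partial M$, which extends to a double cover $M'\to M$. Off the preimage of $\Ga$ there is a tautological locally constant function $\kappa$ with values $\pm1$. It changes sign across that preimage and under the deck transformation.

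The function $\kappa$ orients the preimage of $\reg\Ga$, and the deck transformation reverses this orientation. So the preimage consists of two copies of $\reg\Ga$. Their closures $\Ga_\pm$ can meet only at singular points, so they are disjoint by Theorem \ref{T:max} in $M'$. For small $\rho$, the set $N_\rho(\Ga_+)$ then projects homeomorphically onto $N_\rho(\Ga)$. Thus $\kappa$ descends to a locally constant function on $N_\rho(\Ga)\setminus\Ga$ that distinguishes the two sides.
\end{proof}

\begin{lemma}[Barrier]\label{L:barrier}
Let $q$ be a regular point of a minimal hypersurface $\Ga$ in an open subset of $M$ or of $\tM$, and suppose that $(q,\nu)$ is not a cusp. If $B$ is small and $D\subset B^+$ is relatively compact in $B$, then the trace of $D$ on $\Ga$ has area at most $\Per(D;B^+)$. Hence, if $E\cap B^+\subset\subset B$, deleting $E\cap B^+$ from $E$ does not increase its perimeter.
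\end{lemma}

\begin{proof}
Let $\xi$ be the unit vector field in the direction of $\nabla s+s\nabla h$, where $h=Kt+K'\dist_{\tM}(\cdot,q)^2$. Take $K=0$ if $q\notin\partial\Ga$. If $q\in\partial\Ga$, then $\nabla s\cdot\nabla t=O(s)$ on $\partial M$, and we take $K$ large. Next take $K'$ large, and then $B$ small.

Since $\Delta s=O(s)$, we get $\Div\xi\ge s(2nK'-C(K))\ge0$ in $B^+$. We also have $\xi\cdot\nabla t\ge0$ on $B^+\cap\partial M$, and $\xi=\nu$ on $\Ga$. The divergence theorem on $D$ gives the claim.
\end{proof}

A set $D$ is \emph{concave in $O$} if there is $\ep>0$ such that $\Per(D';O)\ge\Per(D;O)$ whenever $D'\subset D$, $D\setminus D'\subset\subset O$ and $|D\setminus D'|\le\ep$. In the next lemma it is essential that $\theta$ does not depend on $\ep$.

\begin{lemma}[Clearing]\label{L:clear}
Let $K$ be a compact subset of an open set $O$. There is $\theta>0$ with the following property. If $D$ is concave in $O$, $D\subset E$, and $|E\cap O|+\Per(E;O)\le\theta$, then $|D\cap K|=0$.
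\end{lemma}

\begin{proof}
By a covering argument we may assume that $K=\overline B_r$ and $O=B_{4r}$, where these balls lie in the interior or are centered on $\partial M$. Let $D^*$ minimize perimeter in $O$ among the sets that contain $D$ and equal $E$ outside $B_{3r}$. Then $\Per(D^*;O)\le\theta$. By the relative isoperimetric inequality, $|D^*\cap O|$ is small.

If $F$ differs from $D^*$ only in a sufficiently small ball in $B_{3r}$, then
\begin{equation}\label{E:hull}
\Per(F)\ge\Per(F\cup D)+\Per(F\cap D)-\Per(D)\ge\Per(F\cup D)\ge\Per(D^*).
\end{equation}
So the boundary of $D^*$ is stationary with free boundary in $B_{3r}$. For small $\theta$, monotonicity shows that it misses $B_{2r}$. Since the volume is small, $D^*\cap B_{2r}$ is null.
\end{proof}

\section{Almost minimizing measures and their regularity}\label{S:am}

We now set up the space in which the variational arguments take place. We then prove that almost minimizing measures are carried by members of $\cM$.

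\subsection{Regions and cylindrical extensions}

\begin{definition}
Let $S$ be a finite, possibly empty, union of pairwise disjoint members of $\cM$. A \emph{region} is a union $W$ of components of $M\setminus S$ with the following property: whenever $W$ is adjacent to a side, it contains a one-sided neighborhood of every point of that side. The sides $\Si_1,\dots,\Si_r$ adjacent to $W$ are the \emph{sides of $W$}.
\end{definition}

Let $\Si_j^\circ$ be $\Si_j$ with its cusps and its boundary points removed, and let $a_j$ be its area. Attach the cylinders $Z_j=\Si_j^\circ\times[0,1)$ to $W\setminus\partial M$ along $\Si_j^\circ\times\{0\}$. The result is a manifold $\widehat W$ without boundary, with a locally Lipschitz metric of finite volume. It has a natural $1$-Lipschitz projection $\pi:\widehat W\to M$, by which we pull back functions on $M$.

Write $\|\cdot\|$ for the norm of $L^1(\widehat W)$. We use the following notation:
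\[
\begin{array}{cl}
\cB&\text{the functions } f\in BV(\widehat W)\text{ with }|f|\le1,\\
\mu_f&\text{the measure }\frac12\pi_\#|Df|\text{ on }M,\\
P(f)&\text{the total mass }\mu_f(M),\\
\cX&\text{the measurable }z:\widehat W\to\{\pm1\}\text{ that depend only on the height on each }Z_j,\\
\cX^c&\text{the set of }z\in\cX\cap\cB\text{ with }P(z)\le c.
\end{array}
\]
Suppose that $z\in\cX^c$ equals $u_j(\tau)$ on $Z_j$. Then $P(z)$ is the sum of three contributions:
\begin{itemize}
\item the perimeter $\Per(\{z=1\};W)$;
\item for each $j$, the area of the part of $\Si_j^\circ$ on which the trace from $W$ differs from $u_j(0^+)$;
\item for each $j$, the number of jumps of $u_j$ multiplied by $a_j$.
\end{itemize}

We use the following standard facts. Sequences in $\cB$ with bounded $P$ subconverge in $L^1$. If $f_i\to f$ and $\mu_{f_i}\to\mu$, then $\mu\ge\mu_f$. In particular $\cX^c$ is compact. The map $f\mapsto\mu_f$ is convex, and
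\begin{equation}\label{E:sub}
P(f\wedge f')+P(f\vee f')\le P(f)+P(f').
\end{equation}
Finally, let $\zeta_b\ge0$ be Lipschitz functions on $M$ with $\sum\zeta_b\le1$, and let $f'=f+\sum\zeta_b(f_b-f)$. The product rule gives
\begin{equation}\label{E:paste}
\mu_{f'}\le\mu_f+\sum_b\zeta_b(\mu_{f_b}-\mu_f)+\pi_\#\Big(\sum_b|\nabla\zeta_b|\,|f_b-f|\,d\mathrm{vol}\Big).
\end{equation}

\subsection{Local regularity}

The next definition adapts that of Pitts \cite{Pitts}.

\begin{definition}
Let $O\subset M$ be open. A \emph{$\de$-chain in $O$} is a sequence $z^0,\dots,z^m\in\cX$ whose terms agree outside $O\cap W$ (in particular on the cylinders) and satisfy $\|z^{i+1}-z^i\|\le\de$.

We say that $z$ is \emph{$(\ep,\de)$-minimizing in $O$} if every $\de$-chain in $O$ with $z^0=z$ and $\max_iP(z^i)\le P(z)+\de$ satisfies $P(z^m)\ge P(z)-\ep$.

A finite measure $\mu$ on $M$ is \emph{almost minimizing in $O$} if there are $z_k$ that are $(\ep_k,\de_k)$-minimizing in $O$, with $0<\ep_k\to0$, $\de_k>0$ and $\sup P(z_k)<\infty$, such that $\mu_{z_k}\to\mu$ weakly in $O$.

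It is \emph{almost minimizing in small annuli} if each $q\in M$ has a radius $r(q)>0$ such that $\mu$ is almost minimizing in $\An(q;s,s')=\{s<\dist(\cdot,q)<s'\}$ whenever $0<s<s'\le r(q)$.
\end{definition}

\begin{theorem}\label{T:local}
Suppose that $\mu$ is almost minimizing in an open set $O\subset W$. Then $\mu\lc O=\Theta\,\mH^n\lc\Ga$, where $\Ga$ is a stable minimal hypersurface in $O$ and $\Theta$ is a locally constant positive integer on $\reg\Ga$.
\end{theorem}

\begin{proof}
Fix an open set $O'\subset\subset O$ and a map $\psi\in C_c^\infty(O';\R^l)$. Put $\mathbf m(z)=\mu_z(\psi)\in\R^l$. Constants below may depend on $\psi$ but not on $k$.

\medskip\noindent\textbf{Step 1:} \textit{A penalized problem.}
Let $\lambda_k=\ep_k^{1/2}$ and
\[
J(z)=P(z)+\lambda_k|\mathbf m(z)-\mathbf m(z_k)|^2 .
\]
If an amount $\beta$ of perimeter is lost in an $L^1$ limit within $\{P\le P(z_k)\}$, the penalty changes by at most $C\lambda_k\beta$. So for large $k$ the functional $J$ is lower semicontinuous on that set.

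Consider the endpoints of those $\de_k$-chains in $O'$ that start at $z_k$ and along which $J\le J(z_k)=P(z_k)$. They form a compact set, because a limit of endpoints can be appended to one of the chains. Let $z_k^*$ minimize $J$ on this set.

Since $P\le J$ and $z_k$ is $(\ep_k,\de_k)$-minimizing, we have $P(z_k^*)\ge P(z_k)-\ep_k$. Therefore
\begin{equation}\label{E:moment}
|\mathbf m(z_k^*)-\mathbf m(z_k)|^2\le\ep_k^{1/2}.
\end{equation}
Put $w_k=1+2\lambda_k(\mathbf m(z_k^*)-\mathbf m(z_k))\cdot\psi$ and $g_k=w_k^{2/n}g$. Then $g_k\to g$ smoothly, and $P_k(z)=\mu_z(w_k)$ is the perimeter for $g_k$.

Let $z\in\cX$ agree with $z_k^*$ outside $O'$ and satisfy $\|z-z_k^*\|\le\de_k$. Then $J(z)\ge J(z_k^*)$, since otherwise $z$ could be appended to the chain. Expanding the square gives
\begin{equation}\label{E:quasi}
P_k(z_k^*)\le P_k(z)+\lambda_k|\mathbf m(z)-\mathbf m(z_k^*)|^2 .
\end{equation}

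\noindent\textbf{Step 2:} \textit{$\Ga_k=\spt\mu_{z_k^*}\cap O'$ is a minimal hypersurface for $g_k$.}
Let $\rho$ be small, depending on $k$. Use \eqref{E:quasi} with the competitor that equals $-1$ on $B_\rho$. Since $\lambda_k$ is small, the last term can be absorbed, and we get $\mu_{z_k^*}(B_\rho)\le C\rho^n$. Using \eqref{E:quasi} again, we see that $z_k^*$ minimizes $P_k$ in $B_\rho$ up to an error $C\rho^{2n}$.

Near $\partial M$, the even reflection of $z_k^*$ in Fermi coordinates has the same property for the reflected metric, which is Lipschitz. Indeed, a competitor restricts to a competitor on each half.

A set that minimizes perimeter for a Lipschitz metric up to an error $C\rho^{n+1}$ has $C^{1,\alpha}$ boundary outside a closed set of dimension at most $n-7$ \cite{Tam,Simm}. At regular points on the mirror, symmetry makes this boundary orthogonal to the mirror. By \eqref{E:quasi}, $\Ga_k$ is stationary with free boundary for $g_k$. So its $C^{1,\alpha}$ part is smooth by elliptic regularity.

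\medskip\noindent\textbf{Step 3:} \textit{The limit $k\to\infty$.}
Let $f\in C_c^\infty(\reg\Ga_k)$, and move $z_k^*$ by a vector field that is tangent to $\partial M$ and extends $f\nu$. The derivative of $\mathbf m$ along this motion is $\ell_k(f)=\int_{\Ga_k}f\,\partial_\nu(\psi/w_k)$, computed in $g_k$. By \eqref{E:quasi},
\begin{equation}\label{E:almoststable}
Q_k(f)\ge-2\lambda_k|\ell_k(f)|^2\ge-C\lambda_k\Big(\int_{\Ga_k}|f|\Big)^2 .
\end{equation}
The kernel of $\ell_k$ has codimension at most $l$. So $\Ga_k$ is stable in at least one of any $l+1$ disjoint open sets.

As in \cite{Sharp}, pass to a subsequence such that, in each ball of a countable base, $\Ga_k$ is eventually stable or eventually unstable. Then all but at most $l$ points have a neighborhood in which $\Ga_k$ is eventually stable. Theorem \ref{T:cpt} applies away from these points, and by monotonicity no mass concentrates at them. By \eqref{E:almoststable} and smooth convergence, the limit is stable away from these points, and (R1) removes them.

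Thus $\mu_{z_k^*}$ subconverges in $O'$ to the measure $\mu^\psi$ of a stable minimal hypersurface with integer multiplicities. Its mass is at most $\sup P(z_k)$. By \eqref{E:moment}, $\mu^\psi(\psi)=\mu(\psi)$.

\medskip\noindent\textbf{Step 4:} \textit{The limit $l\to\infty$.}
Let $\psi$ consist of the first $l$ terms of a sequence of smooth functions that is dense in $C_c(O')$. Then $\mu^\psi\to\mu$ in $O'$ as $l\to\infty$. By monotonicity the multiplicities are locally bounded. Theorem \ref{T:cpt}, applied to the supports, gives the assertion in $O'$. Since $O'$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Regularity up to the sides}

We call $z\in\cX\cap\cB$ a \emph{local minimizer} if each point of $M$ lies in a ball $B$ such that no change of $z$ in $B\cap W$ lowers $P$. In that case $\mu_z$ is almost minimizing in small annuli.

\begin{proposition}\label{P:structure}
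Let $W$ be a region. Suppose that one of the following holds:
\begin{itemize}
\item[(a)] all sides of $W$ are full, and $\mu$ is almost minimizing in small annuli and has no atoms in $W$;
\item[(b)] $\mu=\mu_z$ for a local minimizer $z$.
\end{itemize}
Then $\mu\lc W=\sum_im_i\,\mH^n\lc\Ga_i$. Here the sum is finite, the $m_i$ are positive integers, and the $\Ga_i\in\cM$ are pairwise disjoint and contained in $W$.

In case (b), the $\Ga_i$ have no touching points. Moreover, each cusp of a side $\Si_j$ has a one-sided neighborhood on which $z=u_j(0^+)$.
\end{proposition}

Nothing is asserted about $\mu\lc S$.

\begin{proof}
By compactness of $M$, there is a finite set $F$ such that $\mu$ is almost minimizing near each point of $M\setminus F$.

\smallskip
\textit{Claim: if $(q,\nu)\in\Si_j$ and $q\notin F$, then $\mu$ vanishes on a one-sided neighborhood of $(q,\nu)$.}

Suppose first that $(q,\nu)$ is not a cusp. Let $z_k$ be an almost minimizing sequence in a small ball $B$ about $q$. After changing signs, we may assume that $z_k=-1$ at the bottom of $Z_j$. We take as ambient space $M$ if $q\in\partial\Ga$, and $\tM$ otherwise, where $\Ga\subset S$ is the hypersurface through $q$. In this space define $\tilde z_k$ to be $z_k$ on $B^+$ and $-1$ elsewhere.

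A change in $B^+$ near $q$ has the same effect on the perimeter of $\tilde z_k$ as on $P(z_k)$. Given any chain near $q$ that starts at $\tilde z_k$, reset its terms to $-1$ on $\{s<0\}$. By Lemma \ref{L:barrier}, this does not increase their perimeters. Hence $\tilde z_k$ is $(\ep_k,\de_k)$-minimizing near $q$ in the uncut ambient space.

By Theorem \ref{T:local}, a limit of the $\mu_{\tilde z_k}$ is carried near $q$ by a stable minimal hypersurface $\widetilde\Ga\subset\{s\ge0\}$. This limit agrees with $\mu$ on $B^+$. If $q\notin\widetilde\Ga$, we are done. If $q\in\widetilde\Ga$, then \eqref{E:balance} with $v=\nu$ shows that the tangent cones at $q$ lie in $\nu^\perp$. So $q$ is a regular point of $\widetilde\Ga$, and Hopf's maximum principle or boundary lemma gives $\widetilde\Ga=\Ga$ near $q$.

Now let $(q,\nu)$ be a cusp, so that we are in case (b), where we may take $F=\emptyset$. Define $\tilde z$ on $M$ in the same way. By Lemma \ref{L:barrier} for $(q,-\nu)$, the set $\{\tilde z=1\}$ minimizes $\Per$ near $q$. It has volume density zero at $q$. By the standard density estimate for minimizers, it is null near $q$. This proves the Claim and the last assertion of the proposition.

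\smallskip
Let $\Ga^*$ be the closure of $(\spt\mu\cap W)\setminus F$. By the Claim, $\Ga^*\cap S\subset F\cup\sing S$. Apply Theorem \ref{T:local} in the sets $\An(q;s,s')\cap W$. It shows that $\Ga^*$ satisfies the hypotheses of (R1) near every $q\in M$. So $\Ga^*$ is a locally stable minimal hypersurface in $M$.

By (R1) and (R3), the closures $\Ga_i$ of the components of $\reg\Ga^*$ belong to $\cM$ and are finite in number. By Theorem \ref{T:max}, they are disjoint from each other and from $S$. Since $\mu$ has no atoms in $W$, the formula for $\mu\lc W$ follows.

In case (b), suppose that some $\Ga_i$ had a touching point. One of the sets $\{z=\pm1\}$ would have density zero there, which the density estimate excludes.
\end{proof}

\section{The min-max construction}\label{S:mm}

In this section $U$ is a connected region whose sides $\Si_1,\dots,\Si_r$ are full. We order them so that $a:=a_1=\max_j a_j$, and we put $a=0$ if $r=0$. We define the widths of $\widehat U$ and prove a deformation theorem for them.

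\subsection{Widths}

Let $Y$ be a compact metric space with a free involution $y\mapsto-y$. Let $w\in\check H^1(Y/\pm;\mathbb Z_2)$ be the class of this double cover. Define $\ind Y$ as the supremum of the $p$ with $w^p\ne0$, and put $\ind\emptyset=-1$. Up to a shift by one, this is the Fadell--Rabinowitz index \cite{FR}. It was used in the Allen--Cahn setting by Gaspar and Guaraco \cite{GG}. It has the following standard properties.
\begin{itemize}
\item[(I1)] $\ind S^p=p$. If there is an odd continuous map $Y\to Y'$, then $\ind Y\le\ind Y'$.
\item[(I2)] A compact symmetric set $\cS\subset L^1\setminus\{0\}$ has a neighborhood whose compact symmetric subsets all have index at most $\ind\cS$.
\item[(I3)] If $h:Y\to\R$ is odd and continuous, then $\ind h^{-1}(0)\ge\ind Y-1$.
\end{itemize}

\begin{definition}
The \emph{$p$-th width} of $\widehat U$ is $c_p=\inf\{c:\ind\cX^c\ge p\}$.
\end{definition}

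\begin{lemma}\label{L:width}
For $p\ge1$ we have $0<c_p\le pa+Cp^{1/(n+1)}$ and $\ind\cX^{c_p}\ge p$.
\end{lemma}

\begin{proof}
We use polynomial sweepouts, following \cite{Gro,Guth,Song}. Triangulate $M$, and identify each top simplex with a fixed Euclidean simplex. Choose linearly independent polynomials $q_0,\dots,q_p$ on $\R^{n+1}$ of degree at most $Cp^{1/(n+1)}$.

For $y\in S^p$, let $z_y$ be the sign of $\sum y_iq_i$ on $U$, and the sign of $\sum y_i(j+\tau)^i$ on $Z_j$. The map $y\mapsto z_y$ is odd and continuous. By Crofton's formula, the perimeter in $U$ is at most $Cp^{1/(n+1)}$. The bottoms of the cylinders contribute at most $\sum a_j$. There are at most $p$ jumps in all the cylinders together. This proves the upper bound.

By compactness, every neighborhood of $\cX^{c_p}$ contains $\cX^{c}$ for some $c>c_p$. So $\ind\cX^{c_p}\ge p$ by (I2). Since $\cX^0=\{\pm1\}$ has index $0$, we get $c_p>0$.
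\end{proof}

\subsection{Sweepouts and tightening}

Fix $p\ge1$, and put $c=c_p$ and $L=3^{2p+1}$. A sequence of odd $L^1$-continuous maps $\phi_i:Y_i\to\cB$ is \emph{admissible} if
\[
\ind Y_i\ge p,\qquad\limsup_{i}\,\sup_{Y_i}P(\phi_i)\le c,\qquad\sup_{Y_i}\dist(\phi_i,\cX)\to0 .
\]
Its \emph{limit set} consists of all subsequential $L^1$ limits of sequences $\phi_i(y_i)$. This is a compact symmetric subset of $\cX^c$. Each of its neighborhoods contains $\phi_i(Y_i)$ for large $i$. So by (I1) and (I2),
\begin{equation}\label{E:limit}
\text{the limit set of an admissible sequence has index at least }p.
\end{equation}
The \emph{critical set} $\cC$ of the sequence consists of those subsequential weak limits of $\mu_{\phi_i(y_i)}$ that have mass $c$. It is compact.

\begin{lemma}\label{L:poly}
Let $\cS\subset\cX^c$ be compact and symmetric, with $\ind\cS\ge p$, and let $\de>0$ be small. There are a finite $p$-dimensional complex $Y$ with a free involution and an odd map $\phi:Y\to\cB$ with the following properties.
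\begin{itemize}
\item[(i)] $\ind Y=p$. The map $\phi$ is affine on each simplex, and sends its vertices to points of $\cS$ within distance $\de$ of each other.
\item[(ii)] There are finite families of even continuous functions $\chi_b:Y\to[0,1]$ with $\max_b\chi_b\equiv1$, such that each support meets fewer than $L$ of the others. Moreover $\spt\chi_b=Y_b\sqcup(-Y_b)$, where the compact sets $Y_b$ can be made as small as we wish.
\end{itemize}
\end{lemma}

\begin{proof}
Take a finite symmetric cover of $\cS$ by balls of radius $\de/2$ centered in $\cS$. A partition of unity gives an odd map from $\cS$ to the nerve, so the nerve has index at least $p$. Restriction to the $p$-skeleton $Y$ is injective on $H^p$ of the quotients, so $\ind Y=p$. Send each vertex to the center of its ball. This gives (i).

For (ii), embed $Y/\pm$ in $\R^{2p+1}$. Take cutoffs that equal $1$ on the cubes of a fine grid and are supported in slightly larger cubes.
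\end{proof}

We shall use the two parameters
\[
\alpha_b=\min\{2\chi_b,1\},\qquad\beta_b=\max\{2\chi_b-1,0\}.
\]
Note that $\beta_b>0$ implies $\alpha_b=1$.

\begin{proposition}[Tightening]\label{P:tight}
Let $\cS$ be as in Lemma \ref{L:poly}. There is an admissible sequence, defined on complexes as in that lemma, such that each map $y\mapsto\mu_{\phi_i(y)}$ is weakly continuous and every $\mu\in\cC$ has the following properties:
\begin{itemize}
\item[(i)] $\mu$ has no atoms in $U$;
\item[(ii)] $\mu=\lim\mu_{f_i}$, where the $f_i$ are convex combinations of elements of $\cS$.
\end{itemize}
\end{proposition}

\begin{proof}
Start with the maps of Lemma \ref{L:poly} for $\de\to0$. They are continuous in the $BV$ norm. To $f\in\cB$ associate the varifold $V_f$ on $M$ with weight $\mu_f\lc U$ and planes normal to $Df/|Df|$. It is even in $f$ and continuous for the $BV$ norm.

We apply the usual pull-tight construction (\cite[4.3]{Pitts}, \cite[\S4.3]{LZ}), using vector fields that are tangent to $\partial M$ and compactly supported in $U$. It gives a map $V\mapsto X_V$ on the varifolds of mass at most $c$, which is continuous into $C^1$. If $V$ is stationary in $U$ with free boundary, then $X_V=0$. Otherwise the time-one flow of $X_V$ strictly lowers the mass of $V$.

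Replace each value $f$ of our maps by its image under the time-one flow of $X_{V_f}$. These flows fix the cylinders and preserve $\cX$. So the new sequence is admissible and has the stated continuity.

Suppose that $P\to c$ along a sequence of new values. Then every limit of the corresponding old varifolds is stationary in $U$, and the flows tend to the identity. So the old and new measures have the same limits. This gives (ii), and monotonicity gives (i).
\end{proof}

\subsection{The combinatorial argument}

The next proof follows the scheme of Almgren and Pitts \cite[4.10]{Pitts}.

\begin{theorem}\label{T:comb}
Let $\{\phi_i\}$ be as in Proposition \ref{P:tight}. Let $\psi:M\to[0,1]$ be continuous, and suppose that $\mu(\psi)=0$ for every $\mu\in\cC$ that is almost minimizing in small annuli. Then for each $\theta>0$ there is $\eta>0$ such that
\[
\ind\big(\cX^{c-\eta}\cup\{z\in\cX^c:\mu_z(\psi)\le\theta\}\big)\ge p .
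\]
\end{theorem}

\begin{proof}
\textbf{Step 1:} \textit{Choice of annuli.}
Let $\mu$ belong to the compact set $\cC'=\{\mu\in\cC:\mu(\psi)\ge\theta/3\}$. There is a point $q$ such that $\mu$ fails to be almost minimizing in arbitrarily small annuli about $q$. Choose $L$ of these annuli, $\An(q;s_k,s_k')$, with $s'_{k+1}<s_k/20$. For each of them take a Lipschitz cutoff $0\le\zeta\le1$ that equals $1$ on the annulus and is supported in $\An(q;s_k/2,2s_k')$. If the annuli are small enough, then $\mu(\zeta)<\theta/(3L)$.

By the definition of almost minimizing, there is $\ep>0$ with the following property. For each of these annuli $\An$ there are finitely many $h_m\in C_c(\An)$ with $|h_m|\le1$, such that no $z\in\cX^c$ with $\max_m|\mu_z(h_m)-\mu(h_m)|\le2\ep$ is $(\ep,\de)$-minimizing in $\An$ for any $\de>0$.

Let $\cN$ be the open set of measures $\mu'$ that satisfy $|\mu'(h_m)-\mu(h_m)|<\ep$ and $\mu'(\zeta)<\theta/(3L)$ for all these $h_m$ and $\zeta$. Cover $\cC'$ by finitely many such sets. By compactness there is $\eta>0$, smaller than the finitely many $\ep$, such that for large $i$ every $f\in\phi_i(Y_i)$ satisfies
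\begin{equation}\label{E:three}
\mu_f\in\text{one of the sets }\cN,\qquad\text{or}\quad P(f)\le c-\eta,\qquad\text{or}\quad\mu_f(\psi)\le\theta/3 .
\end{equation}

\noindent\textbf{Step 2:} \textit{Local deformations.}
Fix $\de>0$, one of the sets $\cN$, and one of its annuli $\An$ with cutoff $\zeta$. We claim that for large $i$, every $f\in\phi_i(Y_i)$ with $\mu_f\in\cN$ is the initial point of an $L^1$-continuous path $(f^\beta)_{0\le\beta\le1}$ in $\cB$ such that
\begin{equation}\label{E:path}
\begin{gathered}
\dist(f^\beta,\cX)\le\de,\qquad\|f^\beta-f\|_{L^1(\widehat U\setminus(\An\cap U))}\le\de,\\
\mu_{f^\beta}(\zeta)\le\mu_f(\zeta)+\de,\qquad\mu_{f^1}(\zeta)\le\mu_f(\zeta)-\eta .
\end{gathered}
\end{equation}
If not, take counterexamples $f_i$ with $f_i\to z\in\cX^c$ and $\mu_{f_i}\to\mu'\ge\mu_z$.

If $\mu'(\zeta)-\mu_z(\zeta)>\ep$, the segment from $f_i$ to $z$ satisfies \eqref{E:path} for large $i$. Otherwise $|\mu_z(h_m)-\mu(h_m)|\le2\ep$ for all $m$, so $z$ is not $(\ep,\de/2)$-minimizing in $\An$. In that case follow the segment to $z$, and then the polygonal path through a chain that lowers $P$ by more than $\ep$. Along the chain, $\mu_\cdot(\zeta)$ and $P$ change by the same amounts. So \eqref{E:path} again holds for large $i$. Both cases are contradictions.

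\medskip\noindent\textbf{Step 3:} \textit{Patching.}
Fix $\de$ and a large $i$, and write $\phi=\phi_i$. Choose the functions $\chi_b$ so that on each $Y_b$ the oscillations of $\phi$, $P(\phi)$, $\mu_\phi(\psi)$ and all the $\mu_\phi(\zeta)$ are at most $\de$. Pick $y_b\in Y_b$. Call $b$ \emph{active} if $\mu_{\phi(y_b)}$ lies in one of the sets $\cN$, and give such a $b$ the $L$ annuli of that set.

We select one annulus for each active $b$, so that $\zeta_b$ and $\zeta_{b'}$ have disjoint supports whenever the supports of $\chi_b$ and $\chi_{b'}$ meet. Among all remaining annuli of indices not yet treated, take one of smallest outer radius and select it for its index. For each neighboring index, discard the annuli whose cutoff has support meeting that of the selected one. By the separation $s'_{k+1}<s_k/20$, each neighbor loses at most one annulus. Every index has fewer than $L$ neighbors, so the process can be completed.

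Let $f_b^\beta$ be the path from Step 2 for $\phi(y_b)$ and the selected annulus. Define
\[
\phi'(y)=\phi(y)+\sum_{b\text{ active}}\alpha_b(y)\,\zeta_b\,\big(\pm f_b^{\beta_b(y)}-\phi(y)\big),
\]
with the sign $\pm$ on $\pm Y_b$. This is an odd continuous map into $\cB$. By \eqref{E:path} it stays within $C\de$ of $\cX$, where $C$ does not depend on $\de$.

The gradient of $\zeta_b$ vanishes on the selected annulus, so the last term of \eqref{E:paste} has mass at most $C\de$. At most $L$ indices contribute at each $y$. Hence
\[
P(\phi'(y))\le P(\phi(y))+C\de,\qquad\mu_{\phi'(y)}(\psi)\le\mu_{\phi(y)}(\psi)+\theta/3+C\de .
\]
Given $y$, choose $b$ with $\chi_b(y)=1$. If $b$ is active, the first inequality improves by $\eta$. If $b$ is not active, we use \eqref{E:three} at $y_b$. In all cases
\[
P(\phi'(y))\le c-\eta+C\de\qquad\text{or}\qquad\mu_{\phi'(y)}(\psi)\le2\theta/3+C\de .
\]
Letting $\de\to0$ and $i\to\infty$ gives an admissible sequence. The theorem follows from \eqref{E:limit} and lower semicontinuity.
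\end{proof}

\begin{corollary}\label{C:exist}
Some $\mu\in\cC$ is almost minimizing in small annuli.
\end{corollary}

\begin{proof}
Otherwise Theorem \ref{T:comb} applies with $\psi\equiv1$ and $\theta=c/2$. Its conclusion contradicts the definition of $c_p$.
\end{proof}

\section{Existence of infinitely many minimal hypersurfaces}\label{S:proof}

Throughout this section we assume, for a contradiction, that \emph{$\cM$ is finite}. We first construct the core. We then show that its widths are realized in its interior, and finally we count.

\subsection{Contracting sides}

Let $\Si$ be a full side of $\Ga\in\cM$. For a subset $D$ of a thin collar, let $\tr D\subset\Si$ be its trace, and put
\[
G(D)=\Per(D;M\setminus\Ga)-\mH^n(\tr D).
\]
In the region $M\setminus\Ga$, let $z_D$ equal $1$ on $D$ and on the cylinder over $\Si$, and $-1$ elsewhere. By Lemma \ref{L:collar}, $P(z_D)=\mH^n(\Si)+G(D)$. In particular $G$ is lower semicontinuous and satisfies the analogue of \eqref{E:sub}.

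We say that $D$ is \emph{$G$-concave} if there is $\ep>0$ such that $G(D')\ge G(D)$ for all $D'\subset D$ with $|D\setminus D'|\le\ep$.

\begin{definition}
A side is \emph{contracting} if it is full and, for some $\rho>0$, every $G$-concave subset of $\Om^\rho$ is null.
\end{definition}

This notion takes the place of the contracting foliations of \cite{Song}.

\begin{lemma}\label{L:contract}
Suppose that $\Si$ is full and that, for some $\rho>0$, we have $G(D)\ge0$ for all $D\subset\Om^\rho$. Then $\Si$ is contracting.
\end{lemma}

\begin{proof}
Since $\cM$ is finite, we may shrink $\rho$ so that $\Om^\rho$ contains no member of $\cM$. We may also assume that $|\Om^\rho\setminus\Om^{\rho/2}|>0$. Proposition \ref{P:structure}(b) and the connectedness of $\Om^\rho$ then give:
\begin{equation}\label{E:null}
\text{if $D\subset\Om^{\rho/2}$ and $z_D$ is a local minimizer, then $D$ is null.}
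\end{equation}
Changes of $z_D$ in the other components of $N_\rho(\Ga)\setminus\Ga$ can only add perimeter. So if $D\subset\Om^{\rho/2}$ and $G(D)=0$, then $z_D$ is a local minimizer. Hence $G>0$ on the non-null subsets of $\Om^{\rho/2}$.

Suppose that there are non-null $G$-concave sets $D_k\subset\Om^{1/k}$. Let $D_k^*$ minimize $G$ among the sets between $D_k$ and $\Om^{\rho/2}$. The computation \eqref{E:hull}, with $G$ in place of $\Per$, gives
\begin{equation}\label{E:star}
G(D)\ge G(D_k^*)\quad\text{for all $D\subset\Om^{\rho/2}$ with $|D_k\setminus D|$ small enough, depending on $k$.}
\end{equation}

We claim that $G(D_k^*)\to0$. Cover the compact $\mH^n$-null set $\sing\Ga\cup\partial\Ga$ by finitely many balls with small total boundary area. Take the part of these balls in the collar, and add a thin normal layer over a large compact part of $\Si^\circ$. The resulting set has small $G$ and contains $\Om^{1/k}$ for large $k$. This proves the claim.

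By compactness and the strict positivity of $G$, it follows that $z_{D_k^*}\to z_\emptyset$ with no loss of perimeter. So the volume and the perimeter of $D_k^*$ tend to zero on compact subsets of $M\setminus\Ga$. By \eqref{E:star}, $D_k^*$ is concave in $M\setminus\Ga$. Lemma \ref{L:clear} therefore gives $D_k^*\subset\Om^{\rho/4}$ for large $k$. Then \eqref{E:star} shows that $z_{D_k^*}$ is a local minimizer. Since $D_k^*\supset D_k$, this contradicts \eqref{E:null}.
\end{proof}

\subsection{The core}

\begin{proposition}\label{P:core}
There is a connected region $U$, all of whose sides are contracting, such that any two members of $\cM$ contained in $U$ intersect.
\end{proposition}

\begin{proof}
Call a connected region \emph{good} if all its sides are contracting. The region $M$ is good, and there are only finitely many good regions. Let $U$ be minimal among them under inclusion.

Let $T\subset U$ be a union of disjoint members of $\cM$, and consider the region $W=U\setminus T$. Assign a sign $\sigma_j$ to each side of $W$. Let $z$ minimize $P$ among the elements of $\cX$ that equal $\sigma_j$ on $Z_j$ for all $j$.

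\smallskip
\textit{Claim 1: $z$ is locally constant on $W$. If $\Si_j$ is not contracting, then $z=\sigma_j$ on a one-sided neighborhood of each point of $\Si_j$.}

Suppose that Proposition \ref{P:structure}(b) yields some $\Ga_i\subset W$. Its sides are full, and $z$ changes sign across it. Reversing the sign of $z$ on a subset $D$ of a thin collar changes $P$ by $G(D)$. By Lemma \ref{L:contract}, all sides of $\Ga_i$ are contracting. So a component of $U\setminus\Ga_i$ is good, against the minimality of $U$. Thus $z$ is locally constant on $W$.

Each point of $\Si_j$ now has a one-sided neighborhood on which $z$ is constant. At cusps the constant is $\sigma_j$, by Proposition \ref{P:structure}. Since $\Si_j$ is connected, the constant is the same at all its points. If it is $-\sigma_j$, then $\Si_j$ is full, and $G\ge0$ on a thin collar as before. So $\Si_j$ is contracting. This proves Claim 1.

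\smallskip
\textit{Claim 2: no $\Ga\in\cM$ with $\Ga\subset U$ has a contracting side.}

Suppose that $\Si^+$ is such a side. Let $W_0$ be the component of $U\setminus\Ga$ adjacent to it. By minimality, $W_0$ is not a good region. So $\Ga$ has a second side $\Si^-$, which is adjacent to $W_0$ and is not contracting.

Take $T=\Ga$, with sign $+1$ on $\Si^-$ and $-1$ on all other sides. A minimizer is constant on $W_0$. The value $-1$ there contributes at most $\mH^n(\Ga)$ to $P$. The value $+1$ contributes at least $\mH^n(\Si^+)=\mH^n(\Ga)$. So some minimizer equals $-1$ on $W_0$. This contradicts Claim 1 for $\Si^-$, and proves Claim 2.

\smallskip
Finally, suppose that $\Ga_1,\Ga_2\in\cM$ are disjoint and contained in $U$. Take $T=\Ga_1\cup\Ga_2$, with sign $+1$ on the sides of $\Ga_1$ and $-1$ on all others. By Claims 1 and 2, a minimizer extends to a locally constant function on the connected set $U\setminus\sing T$. This function equals $1$ on $\reg\Ga_1$ and $-1$ on $\reg\Ga_2$, which is impossible.
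\end{proof}

\subsection{Emptying the collars and the cylinders}

We apply Section \ref{S:mm} to this region $U$. Assume in this subsection that $r\ge1$.

Choose $\rho_0$ so small that the collars $\Om_j=\Om_j^{\rho_0}$ of the sides of $U$ satisfy Lemma \ref{L:collar}, are disjoint, and miss every member of $\cM$ contained in $U$. We also require that $U\cap N_{\rho_0}(S)=\bigcup_j\Om_j$, which holds once the components of $S$ have disjoint $\rho_0$-neighborhoods. Then choose $\rho<\rho_0/2$ such that every $G$-concave subset of each $\Om_j^\rho$ is null. We call $z\in\cX$ \emph{clean at $j$} if it is constant on $\Om_j^\rho\cup Z_j$.

\begin{proposition}\label{P:clean}
Let $p\ge1$ and $c=c_p$. There is $\eta>0$ such that
\[
\ind\big(\cX^{c-\eta}\cup\{z\in\cX^c: z\text{ is clean at every }j\}\big)\ge p .
\]
\end{proposition}

\begin{proof}
Let $K_j$ be the compact set of points of $\Om_j$ whose distance from $S$ lies in $[\rho,2\rho]$. Choose a connected finite union of small balls $O_j$, each interior or centered on $\partial M$, with $K_j\subset O_j\subset\subset\Om_j$. Let $\psi:M\to[0,1]$ be continuous, equal to $1$ on $\bigcup O_j$, and compactly supported in $\bigcup\Om_j$.

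Apply Proposition \ref{P:tight} with $\cS=\cX^c$. By Proposition \ref{P:structure}(a), $\psi$ satisfies the hypothesis of Theorem \ref{T:comb}. For $0\le j\le r$, define the compact symmetric set
\[
\cK_j=\{z\in\cX^c:\ z\text{ is clean at }l\text{ for }l\le j,\quad\mu_z(O_l)\le\theta\text{ for }l>j\}.
\]
Here $\theta$ is small, depending only on the sets $K_l$ and $O_l$. Theorem \ref{T:comb} gives $\eta>0$ such that
\begin{equation}\label{E:induct}
\ind(\cX^{c-\eta}\cup\cK_j)\ge p
\end{equation}
for $j=0$. We assume \eqref{E:induct} for $j-1$ and prove it for $j$. Fix a small $\de>0$.

\medskip\noindent\textbf{Step 1:} \textit{A decreasing chain for each $z\in\cK_{j-1}$.}
By the Poincar\'e inequality on $O_j$, exactly one of $\pm z$ takes the value $1$ on a subset of $O_j$ of volume at most $C\theta$. Call that one \emph{negative}, and assume that $z$ is negative.

For $f\in\cB$, let $f^+$ be $f$ with its values on $Z_j$ replaced by $1$. Put $z^0=z^+$. Let $z^{k+1}$ minimize $P$ among all $w\in\cX$ such that
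\[
w\le z^k,\qquad w=z^k\text{ outside }\Om_j,\qquad\|w-z^k\|\le\de .
\]
The $z^k$ decrease to a limit $z^\infty$. We claim that for $0\le k\le\infty$,
\begin{equation}\label{E:outward}
P(w)\ge P(z^k)\qquad\text{whenever }w\in\cX\text{ and }z^k\le w\le z^0 .
\end{equation}
This is trivial for $k=0$. If it holds for $k$, then \eqref{E:sub} gives $P(w\wedge z^k)\le P(w)$ for all $w\le z^0$ in $\cX$. If in addition $w\ge z^{k+1}$, then $w\wedge z^k$ competes with $z^{k+1}$. This proves \eqref{E:outward} for $k+1$. If $w\ge z^\infty$, then $w\wedge z^k\to z^\infty$, and lower semicontinuity proves \eqref{E:outward} for $k=\infty$.

Now let $w\le z^\infty$ agree with $z^\infty$ outside $\Om_j$, with $\|w-z^\infty\|\le\de/2$. Then $w$ competes with $z^{k+1}$ for all large $k$, so $P(w)\ge P(z^\infty)$. Thus $D=\{z^\infty=1\}\cap\Om_j$ is concave in $O_j$. It is contained in $\{z=1\}$, so Lemma \ref{L:clear} gives $|D\cap K_j|=0$.

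The set $D\cap\Om_j^\rho$ is therefore separated from the rest of $D$. By the same minimality it is $G$-concave, and hence null. So
\begin{equation}\label{E:empty}
z^\infty=-1\quad\text{on }\Om_j^\rho .
\end{equation}
Discard the finite-index terms that follow the first one within $\de$ of $z^\infty$. After relabeling, we have a finite decreasing chain $z^0,\dots,z^m=z^\infty$ with steps of size at most $\de$.

\medskip\noindent\textbf{Step 2:} \textit{The chain acts on nearby functions.}
There is $\varrho(z)\in(0,\de)$ such that
\begin{equation}\label{E:act}
P(f\wedge z^k)\le P(f)+\de\qquad\text{for all $k\le m$ and all $f\in\cB$ with }\|(f-z)_+\|\le\varrho(z).
\end{equation}
Indeed, by the coarea formula, \eqref{E:outward} holds for all $w\in\cB$ between $z^k$ and $z^0$. By compactness and lower semicontinuity, $P(f^+\vee z^k)\ge P(z^k)-\de$ once $\varrho(z)$ is small. Then \eqref{E:sub} gives $P(f^+\wedge z^k)\le P(f^+)+\de$.

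Lowering the inner trace on $\Si_j$ by some amount raises the jump across $\Si_j$ by at most that amount. Equality holds when the outer trace is $1$. Hence
\[
P(f\wedge z^k)-P(f)\le P(f^+\wedge z^k)-P(f^+),
\]
and \eqref{E:act} follows.

Let $T_z^\alpha f$, for $0\le\alpha\le1$, be the polygonal path through $f,\ f\wedge z^0,\dots,\ f\wedge z^m$, with equal time spent on each segment. It is continuous in $(\alpha,f)$. It satisfies $T_z^\alpha f\le f$ and leaves $f$ unchanged on $Z_j$. For $f$ as in \eqref{E:act}, it raises $P$ by at most $\de$, raises $\dist(\cdot,\cX)$ by at most $C\de$, and changes $f$ outside $\Om_j$ by at most $\de$ in $L^1$.

\medskip\noindent\textbf{Step 3:} \textit{Patching and sliding.}
Cover the negative half of $\cK_{j-1}$ by finitely many $L^1$-balls $B(z,\varrho(z)/3)$. Let $\de'$ be smaller than all their radii. Apply Lemma \ref{L:poly} to $\cX^{c-\eta}\cup\cK_{j-1}$ and $\de'$. Choose the $\chi_b$ so that $\phi$ oscillates by at most $\de'$ on each $Y_b$.

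Call $b$ \emph{active} if, after possibly exchanging $Y_b$ with $-Y_b$, we have $\phi(Y_b)\subset B(z_b,\varrho(z_b))$ for one of the chosen centers $z_b$. If $\phi(y)$ is within $\de'$ of $\cK_{j-1}$, then every $b$ with $\chi_b(y)>0$ is active. Let $Y^-$ be the union of the active $Y_b$. On $Y^-$ we have $\int_{O_j}\phi<0$, so $Y^-$ is disjoint from $-Y^-$.

For $y\in Y^-$ we define $\phi'(y)$ in two stages.

First apply to $\phi(y)$ the operators $T_{z_b}^{\alpha_b(y)}$, for active $b$, in a fixed order. At most $L$ of them differ from the identity. Each one lowers the function, and so preserves the hypothesis of \eqref{E:act} for the others.

Then let $\beta(y)$ be the maximum of $\beta_b(y)$ over active $b$. On $Z_j$, replace the function $u_j(\tau)$ by $u_j(\tau-\beta(y))$ for $\tau>\beta(y)$, and by $-1$ for $\tau<\beta(y)$. If $\beta(y)>0$, then $\alpha_b(y)=1$ for some active $b$. By \eqref{E:empty}, the function already equals $-1$ on $\Om_j^\rho$. So the second stage does not raise $P$.

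Extend $\phi'$ oddly to $-Y^-$, and put $\phi'=\phi$ elsewhere. Then $\phi'$ is odd and continuous, it stays within $C\de$ of $\cX$, and $P(\phi')\le P(\phi)+L\de$. For each $y$ there are two cases.
\begin{itemize}
\item All vertices of a simplex containing $y$ are mapped into $\cX^{c-\eta}$. Then $P(\phi'(y))\le c-\eta+L\de$.
\item $\phi(y)$ is within $\de'$ of $\cK_{j-1}$. Then some active $b$ has $\chi_b(y)=1$, so $\phi'(y)$ is identically $1$ or $-1$ on $\Om_j^\rho\cup Z_j$. Outside $\Om_j\cup Z_j$, it is within $C\de$ of an element of $\cK_{j-1}$.
\end{itemize}
Letting $\de\to0$ gives an admissible sequence whose limit set lies in $\cX^{c-\eta}\cup\cK_j$. By \eqref{E:limit}, this proves \eqref{E:induct} for $j$. The case $j=r$ is the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

We now allow $r=0$ again. Let $p\ge1$ and $c=c_p$.

\medskip\noindent\textbf{Step 1:} \textit{$c_p$ is an integer multiple of the area of a member of $\cM$.}

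Let $\cS$ be the set in Proposition \ref{P:clean} if $r\ge1$, and let $\cS=\cX^c$ if $r=0$. Apply Proposition \ref{P:tight} and Corollary \ref{C:exist} to $\cS$. We obtain a measure $\mu$ of mass $c$ that is almost minimizing in small annuli and has no atoms in $U$. Moreover $\mu=\lim\mu_{f_i}$, where the $f_i$ are convex combinations of elements of $\cS$.

Suppose that $r\ge1$. Since $P(f_i)\to c$, the total weight that $f_i$ gives to elements of $\cX^{c-\eta}$ tends to zero. All other $z\in\cS$ are clean at every $j$, so they satisfy $\mu_z(N_\rho(S))=0$. By convexity, $\mu(N_\rho(S))=0$.

So in both cases $c=\mu(U)$. By Proposition \ref{P:structure}(a), $\mu$ is carried by pairwise disjoint members of $\cM$ contained in $U$, with integer multiplicities. By Proposition \ref{P:core}, there is only one of them.

\medskip\noindent\textbf{Step 2:} \textit{$c_p>c_{p-1}+a$.}

Let $r\ge1$, and consider the odd continuous function $h(z)=\int_{1/2}^1u_1\,d\tau$ on $\cS$. It does not vanish at elements that are clean at $1$. So $h^{-1}(0)\subset\cX^{c-\eta}$, and this zero set has index at least $p-1$ by (I3).

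If $h(z)=0$, then $u_1$ has a jump in $(1/2,1)$. Replacing $u_1(\tau)$ by $u_1(\tau/2)$ therefore defines an odd continuous map $h^{-1}(0)\to\cX^{c-\eta-a}$. Hence $c_{p-1}\le c-\eta-a$.

Let $r=0$. Choose an interior ball that misses all members of $\cM$. Let $\psi$ be supported in it and equal to $1$ on a smaller ball $O$. By Proposition \ref{P:structure}(a), Theorem \ref{T:comb} applies to $\psi$. For small $\theta$, the Poincar\'e inequality shows that $h(z)=\int_Oz$ does not vanish when $\mu_z(\psi)\le\theta$. By (I3), $c_{p-1}\le c-\eta$.

\medskip\noindent\textbf{Step 3:} \textit{Counting.}

Let $v_1,\dots,v_N$ be the areas of the members of $\cM$, and put $d_p=c_p-pa$. By Step 2, the sequence $d_p$ is strictly increasing. By Step 1, two of the numbers $c_p,\dots,c_{p+N}$ lie in the same group $v_i\mathbb Z$. The difference of the two corresponding values of $d$ is then a positive element of
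\[
\bigcup_{i=1}^N\bigcup_{k=1}^N(v_i\mathbb Z-ka).
\]
This set is closed and discrete, and it does not depend on $p$. Let $\de_0$ be its smallest positive element. Then $d_{p+N}\ge d_p+\de_0$ for all $p\ge1$, so $d_p$ grows at least linearly. But $d_p\le Cp^{1/(n+1)}$ by Lemma \ref{L:width}.

This contradiction shows that $\cM$ is infinite. Its members satisfy (i)--(iii) by their definition and Theorem \ref{T:cpt}. \qed

\appendix

\section{Proof of Theorem \ref{T:max}}\label{A:max}

We show that $-\log\dist(\cdot,\Ga')$, suitably corrected near $\partial M$, is almost subharmonic on $\Ga$, and that it has no flux at the singular set. It is then bounded. The two-point computation in Step 2 is related to the couplings of Neel \cite{Neel}. See also Naff--Zhu \cite{NZ} for inequalities satisfied by the distance to a smooth minimal hypersurface.

\medskip\noindent\textbf{Step 1:} \textit{The regular parts are disjoint.}

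Suppose that $\Ga$ and $\Ga'$ are transverse at a common regular point. Then they meet in a set of positive $\mH^{n-1}$-measure. This includes the case of a touching point of one hypersurface that is a boundary point of the other. Indeed, the first lies in $M$, so it meets a smooth extension of the second only inside $M$.

Suppose that they are tangent. Then they are locally graphs. By Hopf's maximum principle and boundary lemma, the difference of the graphs changes sign or vanishes identically. Again the intersection has positive $\mH^{n-1}$-measure.

Hence $\Ga\cap\Ga'\subset Z:=\sing\Ga\cup\sing\Ga'$, and $\mH^{n-2}(Z)=0$. Assume from now on that $\Ga\cap\Ga'\ne\emptyset$.

\medskip\noindent\textbf{Step 2:} \textit{A differential inequality.}

Embed $\tM$ isometrically in a Euclidean space. For $x\in M$ and $y\in\partial M$ we have $\nabla t(y)\cdot(x-y)\ge-C|x-y|^2$. So for large $K$, the symmetric function
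\[
\Psi(x,y)=-\log|x-y|+Kt(x)+Kt(y)
\]
satisfies
\begin{equation}\label{E:neumann}
\nabla_y\Psi\cdot\nabla t(y)\ge1\qquad\text{for }y\in\partial M,\ x\in M\setminus\{y\}.
\end{equation}
For $x\in\Ga\setminus\Ga'$ put $u(x)=\max_{y\in\Ga'}\Psi(x,y)$. This function is locally semiconvex on $\reg\Ga\setminus\Ga'$, and it tends to $\infty$ at $\Ga\cap\Ga'$. We work only where $u$ is large. Let $y$ be a maximizer for $x$, and put $d=|x-y|$ and $e=(x-y)/d$. Then $d$ is comparable to $e^{-u(x)}$.

We first check that $y\in\reg\Ga'\setminus\partial\Ga'$. A tangent cone of $\Ga'$ at $y$ lies in $\{w\cdot v\le0\}$, where $v=\nabla_y\Psi\in T_y\tM$ is non-zero because $d$ is small. If $y\notin\partial M$, then \eqref{E:balance} shows that the cone lies in $v^\perp$. If $y\in\partial M$, apply \eqref{E:balance} to the part of $v$ tangent to $\partial M$. Together with \eqref{E:neumann}, it shows that the non-negative function $w\cdot\nabla t$ has non-positive integral over the cone in $B_1$. So the cone lies in $T_y\partial M$. In both cases (R2) gives the assertion.

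Let $x\in\reg\Ga\setminus\partial\Ga$ be a point at which $u$ is twice differentiable. Move $x$ and $y$ along geodesics of $\Ga$ and $\Ga'$ whose velocities $e_i$ and $e_i'$ run through orthonormal bases. The Euclidean mean curvature vectors of $\Ga$ and $\Ga'$ are bounded and normal to $\tM$, so their products with $x-y$ are $O(d^2)$. Also $\Delta_\Ga t$ and $\Delta_{\Ga'}t$ are bounded. Since $u-\Psi$ has a minimum at $(x,y)$, we obtain
\[
\Delta u\ge d^{-2}\sum_i\Big(2\big((e_i-e_i')\cdot e\big)^2-|e_i-e_i'|^2\Big)-C .
\]

Let $\vartheta\in[0,\pi/2]$ be the angle between $T_x\Ga$ and the parallel translate of $T_y\Ga'$. The first order conditions show that $e$ is within $O(d)$ of a unit normal of $\Ga'$, and that
\[
d\,|\nabla u|=\sin\vartheta+O(d).
\]
Choose the bases so that $e_i-e_i'=O(d)$ for $i<n$ and $|e_n-e_n'|=2\sin(\vartheta/2)+O(d)$. Then $|(e_n-e_n')\cdot e|=\sin\vartheta+O(d)$. We have
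\[
2\sin^2\vartheta-4\sin^2(\vartheta/2)=2\cos\vartheta\,(1-\cos\vartheta)\ge\cos\vartheta\,\sin^2\vartheta .
\]
Therefore $\Delta u\ge\cos\vartheta\,|\nabla u|^2-C|\nabla u|-C$.

Let $\mathbf B$ be the set of $x\in\reg\Ga\setminus\Ga'$ that have a maximizer with $\vartheta\ge\pi/3$. Almost everywhere on $\mathbf B$, $|\nabla u|$ is comparable to $e^u$. So, almost everywhere,
\begin{align}
\Delta u&\ge\tfrac14|\nabla u|^2-f,\qquad f:=C(1+e^{2u}\mathbf 1_{\mathbf B}),\label{E:a}\\
\Delta u&\ge-C_1e^{-u}|\nabla u|^2-C .\label{E:b}
\end{align}
Both inequalities hold weakly against non-negative Lipschitz functions with compact support in $\Ga\setminus Z$, supported where $u$ is large. These functions need not vanish on $\partial\Ga$. Indeed, the singular part of $\Delta u$ is non-negative by semiconvexity. The boundary term has the right sign, because $\nabla u\cdot\nabla t\ge0$ near $\partial\Ga$ by \eqref{E:neumann} and symmetry.

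\medskip\noindent\textbf{Step 3:} \textit{$\int_{\{T\le u\le T+1\}}f\to0$ as $T\to\infty$.}

We claim that there is $R$ such that, for all $x\in\mathbf B$ with $d$ small,
\begin{equation}\label{E:curv}
\int_{\Ga\cap B_{Rd}(x)}|A|^2+\int_{\Ga'\cap B_{Rd}(x)}|A|^2\ge R^{-1}d^{\,n-2}.
\end{equation}
If not, take counterexamples with $R\to\infty$ and $d\to0$, and rescale by $1/d$. By Theorem \ref{T:cpt}, the two hypersurfaces subconverge to minimal hypersurfaces in Euclidean space or in a half-space, with totally geodesic regular parts.

Each limit is a union of hyperplanes, or of half-hyperplanes orthogonal to the boundary. Its pieces are disjoint, since two that met would do so in dimension $n-1$. So the limits have no singular points, and the convergence is smooth. The pieces through the limits of $x$ and of $y$ make an angle of at least $\pi/3$, so they cross transversally. The crossing persists before the limit, and it lies in $M$ for the reason given in Step 1. This contradicts Step 1 and proves \eqref{E:curv}.

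By Vitali's covering lemma, the area bound in (R3), and \eqref{E:curv},
\[
e^{2T}\,\mH^n\big(\mathbf B\cap\{T\le u\le T+1\}\big)\le C\int_{G_T}|A|^2 .
\]
Here $G_T$ consists of the points of either hypersurface that lie within $Ce^{-T}$ of the other. These sets shrink to the null set $\Ga\cap\Ga'$, and $|A|^2$ is integrable by (R3). Since also $\mH^n(\{u\ge T\})\to0$, Step 3 follows.

\medskip\noindent\textbf{Step 4:} \textit{$E_T:=\int_{\{T<u<T+1\}}|\nabla u|^2\to0$ as $T\to\infty$.}

Let $\gamma(u)$ equal $0$ for $u\le T$, equal $u-T$ on $[T,T+1]$, and equal $e^{-(u-T-1)/8}$ for $u\ge T+1$. Then $\gamma'+\gamma/4\ge\mathbf 1_{(T,T+1)}+\gamma/8$. Test \eqref{E:a} with $\gamma(u)\chi^2$, where $\chi$ is a cutoff for $Z$ from (R3). After absorbing the cross term we get
\[
\int_{\{T<u<T+1\}}\chi^2|\nabla u|^2\le\int f\gamma(u)+8\int|\nabla\chi|^2 .
\]
Let $\chi\to1$. Then $E_T\le C\sup_{T'\ge T}\int_{\{T'\le u\le T'+1\}}f$, which tends to zero by Step 3.

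\medskip\noindent\textbf{Step 5:} \textit{Iteration.}

Put $V(k)=\mH^n(\{u>k\})$ and $h(u)=\exp(-C_1e^{-u})$. For large $u$ we have $\frac12\le h\le1$, and \eqref{E:b} gives $\Div(h(u)\nabla u)\ge-C$ weakly.

Let $k$ be large and $0<l\le1$, and put $v=\min\{(u-k)_+,l\}$. For $T>k+1$, test the last inequality with $v\,(1-(u-T)_+)_+\,\chi$. The gradient of $u$ is bounded on $\{u\le T+1\}$, so we may let $\chi\to1$. This gives
\[
\frac12\int_{\{k<u<k+l\}}|\nabla u|^2\le l\,E_T+Cl\,V(k).
\]
Let $T\to\infty$ and use Step 4. We obtain $\int|\nabla v|^2\le Cl\,V(k)$.

The function $v$, extended by $l$ on $\Ga\cap\Ga'$, is Lipschitz. So \eqref{E:MS} and the Cauchy--Schwarz inequality give
\[
V(k+l)\le C\big(l^{-1/2}\,V(k)\big)^{n/(n-1)} .
\]
Iterating with $l=\frac12,\frac14,\dots$ shows that $V(k+1)=0$ as soon as $V(k)$ is small enough. This is the case for large $k$. But $u\to\infty$ at a point of $\Ga\cap\Ga'$, so $V(k)>0$ for every $k$. This contradiction proves the theorem. \qed

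\begin{thebibliography}{99}

\bibitem{Alm} F.~Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.

\bibitem{BLPS} C.~Bellettini, M.~Li, D.~Parise and L.~Sarnataro, \emph{Regularity and compactness theory of stable free-boundary minimal hypersurfaces}, arXiv:2610.09596.

\bibitem{CL} M.~Cicalese and G.~P.~Leonardi, \emph{A selection principle for the sharp quantitative isoperimetric inequality}, Arch. Ration. Mech. Anal. \textbf{206} (2012).

\bibitem{DR} C.~De Lellis and J.~Ramic, \emph{Min-max theory for minimal hypersurfaces with boundary}, Ann. Inst. Fourier \textbf{68} (2018).

\bibitem{FR} E.~Fadell and P.~Rabinowitz, \emph{Bifurcation for odd potential operators and an alternative topological index}, J. Funct. Anal. \textbf{26} (1977).

\bibitem{GG} P.~Gaspar and M.~Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

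\bibitem{Gro} M.~Gromov, \emph{Dimension, nonlinear spectra and width}, Lecture Notes in Math. \textbf{1317}, Springer, 1988.

\bibitem{GJ} M.~Gr\"uter and J.~Jost, \emph{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986).

\bibitem{GLWZ} Q.~Guang, M.~Li, Z.~Wang and X.~Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces II: general Morse index bounds and applications}, Math. Ann. \textbf{379} (2021).

\bibitem{Guth} L.~Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. \textbf{18} (2009).

\bibitem{HI} G.~Huisken and T.~Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001).

\bibitem{Ilm} T.~Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{4} (1996).

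\bibitem{IMN} K.~Irie, F.~C.~Marques and A.~Neves, \emph{Density of minimal hypersurfaces for generic metrics}, Ann. of Math. \textbf{187} (2018), 963--972.

\bibitem{LZ} M.~Li and X.~Zhou, \emph{Min-max theory for free boundary minimal hypersurfaces I: regularity theory}, J. Differential Geom. \textbf{118} (2021); arXiv:1611.02612.

\bibitem{YLi} Y.~Li, \emph{Existence of infinitely many minimal hypersurfaces in higher-dimensional closed manifolds with generic metrics}, J. Differential Geom. \textbf{124} (2023), 381--395.

\bibitem{MN} F.~C.~Marques and A.~Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. \textbf{209} (2017).

\bibitem{MS} J.~Michael and L.~Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973).

\bibitem{NZ} K.~Naff and J.~Zhu, \emph{Half-space intersection properties for minimal hypersurfaces}, arXiv:2401.09669.

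\bibitem{Neel} R.~Neel, \emph{A martingale approach to minimal surfaces}, J. Funct. Anal. \textbf{256} (2009).

\bibitem{Pitts} J.~Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Mathematical Notes \textbf{27}, Princeton University Press, 1981.

\bibitem{SS} R.~Schoen and L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981).

\bibitem{Sharp} B.~Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. \textbf{106} (2017).

\bibitem{Simm} D.~Simmons, \emph{Regularity of almost-minimizers of H\"older-coefficient surface energies}, Discrete Contin. Dyn. Syst. \textbf{42} (2022).

\bibitem{Simon} L.~Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. \textbf{26} (1987).

\bibitem{Song} A.~Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. \textbf{197} (2023), 859--895.

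\bibitem{Tam} I.~Tamanini, \emph{Boundaries of Caccioppoli sets with H\"older-continuous normal vector}, J. Reine Angew. Math. \textbf{334} (1982).

\bibitem{Wang} Z.~Wang, \emph{Existence of infinitely many free boundary minimal hypersurfaces}, J. Differential Geom. \textbf{126} (2024); arXiv:2001.04674.

\bibitem{Wic} N.~Wickramasekera, \emph{A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations \textbf{51} (2014).

\bibitem{Yau} S.-T.~Yau, \emph{Problem section}, Seminar on Differential Geometry, Ann. of Math. Stud. \textbf{102}, Princeton University Press, 1982.

\end{thebibliography}

\end{document}
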